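\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ap}{\alpha}
\newcommand{\sm}{\sigma}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\dt}{\delta}
\newcommand{\vep}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
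\numberwithin{equation}{subsection}

\title[Partial regularity and singular solutions]{Partial regularity and almost everywhere singular solutions for fully nonlinear integro-differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we ask whether viscosity solutions of translation invariant, uniformly elliptic integro-differential Isaacs equations of order $\sm$ are classical, at least almost everywhere. By an Alexandroff-Bakelman-Pucci estimate for a selected set of slopes, we show that they are classical outside a set of dimension at most $n-c(\ld/\Ld)^n$ when $2-\sm\le c(\ld/\Ld)^n$. The kernels may be nonsymmetric. Without a restriction of this kind the answer is negative. For every $n\ge1$ and $\sm\in(1,2)$ we construct an equation with smooth symmetric kernels and a solution for which the integrals in the equation diverge at almost every point. Moreover, for every $\sm\in(0,2)$ and $\ap>0$, a solution can fail to be $C^{1,\ap}$ at almost every point.
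\end{abstract}

\thanks{2020 Mathematics Subject Classification: 35R09, 47G20, 35J60, 35B65, 35D40}

\maketitle

\section{Introduction}\label{sec-1}

In this paper, we study the pointwise regularity of solutions to nonlinear equations built from the {\it integro-differential operators}
\begin{equation}\label{eq-L}
\cL_K u(x)=\int_{\R^n}\bigl[u(x+y)-u(x)-(\n u(x)\cdot y)\chi_{B_1}(y)\bigr]K(y)\,dy .
\end{equation}
Here $K$ is the jump intensity of a L\'evy process. If $K$ is even, then
$$\cL_Ku(x)=\frac12\int_{\R^n}\dt u(x,y)K(y)\,dy,\qquad \dt u(x,y)=u(x+y)+u(x-y)-2u(x).$$
When two opposing players control the jumps, one is led to the {\it Isaacs operator}
\begin{equation}\label{eq-I}
\cI u(x)=\inf_{\beta}\sup_{K\in\cK_\beta}\cL_Ku(x),
\end{equation}
where the $\cK_\beta$ are nonempty families of kernels which do not depend on $x$. Solutions of $\cI u=0$ are known to be $C^{1,\ap}$ for a small $\ap>0$. If the order of the operator exceeds $1+\ap$, this does not guarantee that the integrals \eqref{eq-L} converge.

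\subsection{Operators}
Let $0<\sm<2$ and $0<\ld\le\Ld$. All kernels in this paper satisfy
\begin{equation}\label{eq-K0}
(2-\sm)\frac{\ld}{|y|^{n+\sm}}\le K(y)\le(2-\sm)\frac{\Ld}{|y|^{n+\sm}} .
\end{equation}
We write $\cM^+u$ and $\cM^-u$ for the supremum and the infimum of $\cL_Ku$ over all such measurable kernels, symmetric or not. For the kernels of an Isaacs operator we also require that
\begin{equation}\label{eq-K1}
|\n K(y)|\le \Ld_1|y|^{-n-\sm-1}
\end{equation}
with a common constant $\Ld_1$, whose size will play no role.

As in \cite{KL1}, moving the cutoff in \eqref{eq-L} produces a drift. For $\sm>1$ we move it to infinity:
\begin{equation}\label{eq-drift}
\cL_Ku(x)=\int_{\R^n}\bigl[u(x+y)-u(x)-\n u(x)\cdot y\bigr]K(y)\,dy+\fb_K\cdot\n u(x),
\end{equation}
where $\fb_K=\int_{|y|\ge1}yK(y)\,dy$ satisfies $|\fb_K|\le C(n)(2-\sm)\Ld/(\sm-1)$. We denote by $\cM^\pm_\infty u$ the supremum and the infimum of the integral in \eqref{eq-drift}. These operators are homogeneous of order $\sm$ under dilations, and they do not change when an affine function is added to $u$.

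\begin{definition}
Let $u$ be measurable on $\R^n$ and continuous in an open set $\Omega$, with $|u(x)|\le C(1+|x|)^{s}$ for some $s<\sm$. A {\it test function from above} at $x\in\Omega$ is a function $\psi\ge u$ with $\psi(x)=u(x)$ which is $C^2$ in a ball around $x$ and equals $u$ outside that ball. We say that $\cI u\ge f$ in $\Omega$ in the {\it viscosity sense} if $\cI\psi(x)\ge f(x)$ for all such $x$ and $\psi$. The reverse inequality is defined with test functions from below. Inequalities involving extremal operators and $\n u$ are understood in the same way.
\end{definition}

A {\it concave paraboloid of opening $t$ and vertex $z$} is a function $P(x)=c-\frac t2|x-z|^2$. It {\it touches $w$ from below at $x$} if $P\le w$ on all of $\R^n$ and $P(x)=w(x)$. A function $u$ is {\it $C^{k,\ap}$ at $x$} if $u(x+y)$ differs from a polynomial in $y$ of degree at most $k$ by $O(|y|^{k+\ap})$ as $y\to0$. The mean value of $F$ over $B_r(x)$ is denoted by $(F)_{x,r}$.

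\subsection{Main equation}
We consider bounded viscosity solutions of
\begin{equation}\label{eq-main}
\cI u=0\quad\text{in }B_1,
\end{equation}
where $\cI$ is given by \eqref{eq-I} and its kernels satisfy \eqref{eq-K0} and \eqref{eq-K1}. No convexity is assumed. We call $u$ {\it classical at $x$} if it is differentiable at $x$, the integrals \eqref{eq-L} converge absolutely, and \eqref{eq-main} holds at $x$. For $\sm\le1$ every solution is classical, by the $C^{1,\ap}$-estimate. For $1<\sm<2$ there are two basic questions. Is every solution classical, at least in low dimensions? If not, is it classical almost everywhere?

\subsection{Known results and key observations}
For uniformly elliptic equations $F(D^2u)=0$, solutions are classical in the plane \cite{N}, while nonclassical solutions exist in dimensions five and higher \cite{NV1,NTV}. In every dimension, solutions are twice differentiable almost everywhere \cite{T}. Armstrong, Silvestre and Smart \cite{ASS} applied Lin's $W^{2,\vep}$-estimate \cite{L} to the derivatives of $u$, and showed that the singular set has dimension less than $n$ if $F\in C^1$.

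For nonlocal equations, the $C^{1,\ap}$-estimate is due to Caffarelli and Silvestre \cite{CS1}. It was extended to nonsymmetric kernels in \cite{KL1,KL2,CD} and to rough kernels in \cite{Kr}. Solutions of concave equations with symmetric kernels are classical \cite{CS2,Se}. We refer to \cite[Chapter 3]{FR} for an account of this theory. Yu \cite{Y} proved a $W^{\sm,\vep}$-estimate for the special kernels $(2-\sm)\langle Ay,y\rangle|y|^{-n-\sm-2}$, using the integral Alexandroff-Bakelman-Pucci (A-B-P) estimate of Guillen and Schwab \cite{GS}. That route is closed for the class \eqref{eq-K0}: Jiang and Xu \cite{JX} recently found a linear operator with measurable dependence on $x$ which admits no $L^p$ maximum estimate for any finite $p$. To our knowledge, both questions above have remained open.

We obtain the following results.

$\bullet$ If $2-\sm\le c(n)(\ld/\Ld)^n$, then every solution of \eqref{eq-main} is classical outside a set of Hausdorff dimension at most $n-c(n)(\ld/\Ld)^n$ (Theorem \ref{thm-partial}).

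$\bullet$ For every $n\ge1$ and every $\sm\in(1,2)$, there is an equation \eqref{eq-main} with smooth even kernels and a solution which is classical only on a set of measure zero (Theorem \ref{thm-sing}). So both questions have a negative answer, already on the line.

$\bullet$ For every $n\ge1$, $\sm\in(0,2)$ and $\ap>0$, there is such an equation with a solution which fails to be $C^{1,\ap}$ at almost every point (Theorem \ref{thm-sing}).

The proofs rest on three observations.

$\bullet$ The nonlocal A-B-P argument can be run on just that part of the contact set whose slopes lie in a chosen set. We choose the slopes which force the contact point away from all contact points found before. For second order equations this choice is due to Mooney \cite{M}, within the method of sliding paraboloids \cite{Sa}. Kim and Lee \cite[Section 2]{KL1} also restrict the slopes, to those for which the drift has a favorable sign.

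$\bullet$ The nonlocal A-B-P estimate controls only a neighborhood of the contact set, whose radius is a power of $2^{-1/(2-\sm)}$. When this radius is small in terms of $\Ld/\ld$, we can improve the flatness of a solution on most cubes of a fixed size and iterate. A related use of estimates valid down to a small scale appears in \cite{DS}.

$\bullet$ The contact sets themselves may have measure zero. We build a lacunary series in which each term damps all later terms on a set of small measure containing its extrema. Away from that set, jumps of a suitable length give a contribution of either sign. As in the examples of Nadirashvili and Vl\u adu\c t \cite{NV1,NV2}, the operator is then found from the solution by checking a condition on pairs of points.

\subsection{Outline of paper}
Section \ref{sec-abp} contains the A-B-P estimate for selected slopes and the estimates in measure which follow from it. In Section \ref{sec-special} we construct the lacunary series and estimate its second differences. These two sections are independent of each other. In Section \ref{sec-reg} we prove the partial regularity theorem and construct the equations with singular solutions.

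\section{A nonlocal A-B-P estimate for selected slopes}\label{sec-abp}

In this section $\ld=1$ and $15/8\le\sm<2$. The letters $C$ and $c$ denote positive constants depending only on $n$. We set
$$\rho=2^{-\frac1{2-\sm}},\qquad d\fm(r)=(2-\sm)r^{1-\sm}\,dr,$$
so that $\fm([\rho^{j+1},\rho^j])=2^{-j-1}$.

Let $\cS$ be the class of measurable functions $v$ on $\R^n$, continuous in $B_{4\sqrt n}$, such that $|v(x)|\le(1+|x|)^{7/4}$ on $\R^n$ and
\begin{equation}\label{eq-S}
\cM^-_\infty v\le|\n v|+1,\qquad \cM^+_\infty v\ge-|\n v|-1\qquad\text{in }B_{4\sqrt n}.
\end{equation}
Note that $-\cS=\cS$. Given $v\in\cS$, we put
$$w=\min\{v+3|x|^2,\ 5n+2\}.$$
Since $|v|\le2+2|x|^2$, the function $w$ is continuous on $\R^n$ and $w\ge-2$. It equals $v+3|x|^2$ in $B_{\sqrt n}$ and $5n+2$ outside $B_{3\sqrt n}$.

For $t\ge1$, let $\cA_t$ be the set of points at which $w$ is touched from below by a concave paraboloid of opening $t$. These sets increase with $t$, and $\R^n\setminus\cA_1\subset B_C$.

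\subsection{Estimates at contact points}
The first lemma is a form of the ring estimate of \cite{CS1,KL1}.

\begin{lemma}\label{lem-ring}
If a concave paraboloid $P$ of opening $t\ge1$ touches $w$ from below at $x$, then $|\n P(x)|\le Ct$ and
$$\int_0^1r^{-2}(w-P)_{x,r}\,d\fm(r)\le C\Ld t.$$
\end{lemma}

\begin{proof}
The maximum of $P$ is $w(x)+|\n P(x)|^2/(2t)$, and it is at most $5n+2$. This gives the gradient bound. By Fubini's theorem it remains to show that
\begin{equation}\label{eq-ring}
(2-\sm)\int_{B_1}\frac{(w-P)(x+y)}{|y|^{n+\sm}}\,dy\le C\Ld t .
\end{equation}

(Case 1: $w(x)=5n+2$.) Here $\n P(x)=0$ and $(w-P)(x+y)\le t|y|^2/2$, which gives \eqref{eq-ring}.

(Case 2: $w(x)<5n+2$.) Here $|x|<3\sqrt n$, and $\widetilde P=P-3|\cdot|^2$ touches $v$ from below at $x$. Put $\mu(y)=v(x+y)-v(x)-\n\widetilde P(x)\cdot y$. By the touching and the growth of $v$, we have $\mu^-(y)\le Ct\min\{|y|^2,|y|^{7/4}\}$. We use in \eqref{eq-S} the test function which equals $\widetilde P$ in $B_\vep(x)$, and obtain
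$$(2-\sm)\int_{|y|>\vep}\frac{\mu^+(y)}{|y|^{n+\sm}}\,dy\le|\n\widetilde P(x)|+1+C\Ld t\le C\Ld t .$$
Now let $\vep\to0$ and use $(w-P)(x+y)\le\mu(y)+\frac{t+6}2|y|^2$.
\end{proof}

Fix $t\ge1$. Let $\Gamma_t$ be the supremum of all concave paraboloids of opening $t$ lying below $w$. Thus $\Gamma_t+\frac t2|x|^2$ is the convex envelope of $w+\frac t2|x|^2$. The function $f=w-\Gamma_t$ is continuous, bounded and nonnegative, and it vanishes on $\cA_t$.

We call $(x,z)$ a {\it contact pair} if a concave paraboloid of opening $t$ and vertex $z$ touches $f$ from below at $x$. Equivalently, $tz$ is the slope of a supporting plane of $f+\frac t2|\cdot|^2$ at $x$. Every $z\in\R^n$ occurs in some contact pair, and $(x,x)$ is a contact pair whenever $x\in\cA_t$.

\begin{lemma}\label{lem-pair}
There is a constant $C_1=C_1(n)\ge4$ with the following property. Let $(x,z)$ be a contact pair and let $1\le j\le6$. Then $x\in\cA_{2t}$, and there is some $r\in[\rho^{j+1},\rho^j]$ such that
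$$|z'-z|\le C_1\Ld r\quad\text{for every contact pair $(x',z')$ with }|x'-x|\le r/2 .$$
\end{lemma}

\begin{proof}
Let $R$ be the paraboloid belonging to $(x,z)$. A convex function has a supporting plane at each point, so there is a concave paraboloid $P\le\Gamma_t$ of opening $t$ with $P(x)=\Gamma_t(x)$. Then $P+R$ touches $w$ from below at $x$, and hence $x\in\cA_{2t}$. Moreover $0\le f-R\le w-(P+R)$. By Lemma \ref{lem-ring}, there is $r\in[\rho^{j+1},\rho^j]$ with $(f-R)_{x,r}\le C\Ld tr^2$.

Let $R'$ be the paraboloid belonging to $(x',z')$. The function $R'-R$ is affine with gradient $t(z'-z)$. It lies below $f-R$ and is nonnegative at $x'$. Since $B_{r/2}(x')\subset B_r(x)$, we get
$$c\,t\,|z'-z|\,r\le\bigl((R'-R)^+\bigr)_{x,r}\le C\Ld tr^2 .\qedhere$$
\end{proof}

\subsection{A-B-P estimate on a part of the contact set}
For $Z\subset\R^n$, let $\cC(Z)$ be the set of all $x$ such that $(x,z)$ is a contact pair for some $z\in Z$.

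\begin{thm}\label{thm-abp}
For every measurable set $Z\subset\R^n$,
$$|Z|\le C\Ld^n\,\bigl|\{y:\dist(y,\cC(Z))<\rho^6\}\bigr| .$$
\end{thm}

\begin{proof}
For each $x\in\cC(Z)$ choose a contact pair $(x,z)$, and take the radius $r$ from Lemma \ref{lem-pair} with $j=6$. Vitali's lemma gives countably many such triples $(x_i,z_i,r_i)$ for which the balls $B_{r_i/10}(x_i)$ are disjoint and the balls $B_{r_i/2}(x_i)$ cover $\cC(Z)$. Then the closed balls of radius $C_1\Ld r_i$ centered at $z_i$ cover $Z$. Hence $|Z|\le C\Ld^n\sum_i|B_{r_i/10}(x_i)|$, and the assertion follows because $r_i\le\rho^6$.
\end{proof}

\subsection{Estimates in measure}
We write $H_t(d)=\{x\in\R^n:\dist(x,\cA_t)>d\}$.

\begin{lemma}\label{lem-measure}
If $C_1\Ld\rho\le1$, then $|H_{2^k}(\rho^3)|\le C\Ld^n/k$ for every integer $k\ge1$.
\end{lemma}

\begin{proof}
Fix $t\ge1$ and select $Z=H_t(\rho^3)$. Let $(x,z)$ be a contact pair with $z\in Z$. Suppose that some $x'\in\cA_t$ satisfies $|x'-x|\le\rho^5/2$. Lemma \ref{lem-pair} with $j=4$, applied to the pair $(x',x')$, gives $|x'-z|\le C_1\Ld\rho^4\le\rho^3$. This contradicts $z\in Z$.

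Thus $\cC(Z)$ has distance at least $\rho^5/2\ge2\rho^6$ from $\cA_t$. It is also contained in $\cA_{2t}$. Theorem \ref{thm-abp} therefore yields
$$|H_t(\rho^3)|\le C\Ld^n\bigl(|H_t(\rho^6)|-|H_{2t}(\rho^6)|\bigr).$$
We sum over $t=1,2,4,\dots,2^{k-1}$. Since the sets $H_t(d)$ decrease with $t$ and $|H_1(\rho^6)|\le C$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem-step}
There is a number $\theta=2^{-q}$, with an integer $1\le q\le C\Ld^n$, such that the following holds if $2-\sm\le c\Ld^{-n}$. Let $v\in\cS$, and divide $Q_0=[-\frac12,\frac12]^n$ into cubes $Q$ of side $\theta$ with centers $x_Q$.

$(a)$ For every $Q$, the function $\theta^{1/2}v(x_Q+\theta\,\cdot)$ belongs to $\cS$.

$(b)$ For all but at most $2^{-16}\theta^{-n}$ of the cubes $Q$, there is an affine function $\ell$ such that $\theta^{-3/2}(v-\ell)(x_Q+\theta\,\cdot)$ belongs to $\cS$.
\end{lemma}

\begin{proof}
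Choose $k\le C\Ld^n$ so that the bound in Lemma \ref{lem-measure} is at most $2^{-17}$, and set $t=2^k$. Let $q=4k+q_0$, where $q_0=q_0(n)$ is large. Then $t\theta^{1/4}$ is as small as we wish in terms of $n$. Finally, take $c$ so small that $C_1\Ld\rho\le\theta$. Part $(a)$ follows directly by scaling.

For $(b)$, we apply Lemma \ref{lem-measure} to $v$ and to $-v$. Outside a set of measure at most $2^{-16}$, each $x\in Q_0$ has distance at most $\rho^3$ from both contact sets. So all but at most $2^{-16}\theta^{-n}$ cubes contain such a point $x$. Let $Q$ be one of these cubes. We obtain points $x_1,x_2\in B_{2\rho^3}(x)$ and quadratic polynomials
$$P_1\le v\le P_2\quad\text{on }\R^n,$$
with $D^2P_2=-D^2P_1=(t+6)\,\mathrm{Id}$, $P_i(x_i)=v(x_i)$ and $|\n P_i(x_i)|\le Ct$.

The balls $B_\rho(x_i)$ lie in $B_{\sqrt n}$. By Lemma \ref{lem-ring}, there is a common radius $r\in[\rho^2,\rho]$ with
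$$(v-P_1)_{x_1,r}+(P_2-v)_{x_2,r}\le C\Ld tr^2 .$$
Both balls contain $B_{r/2}(x)$, and $P_2-P_1$ is convex. Hence $(P_2-P_1)(x)\le C\Ld t\rho^2\le Ct\theta^2$. Since $P_2-P_1$ has the form $(t+6)|\cdot-y_0|^2+d$ with $d\ge0$, it follows that
$$(P_2-P_1)(y)\le Ct(\theta^2+|y-x|^2)\quad\text{on }\R^n.$$

Let $\ell$ be the tangent plane of $P_1$ at $x$. Then $|v-\ell|$ obeys the same bound, and $|\ell(x)|+|\n\ell|\le Ct$. Using the growth of $v$ where $|y-x_Q|\ge1$, we conclude that
$$|v-\ell|(y)\le Ct\,(\theta+|y-x_Q|)^{7/4}\quad\text{on }\R^n .$$
Thus $\tilde v=\theta^{-3/2}(v-\ell)(x_Q+\theta\,\cdot)$ satisfies $|\tilde v(y)|\le Ct\theta^{1/4}(1+|y|)^{7/4}$. In $B_{4\sqrt n}$ it satisfies
$$\cM^-_\infty\tilde v\le\theta^{\sm-1}|\n\tilde v|+\theta^{\sm-3/2}(|\n\ell|+1)\le|\n\tilde v|+Ct\theta^{1/4},$$
together with the corresponding inequality for $\cM^+_\infty$. So $\tilde v\in\cS$ if $q_0$ is large.
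\end{proof}

\subsection{Discussion of the A-B-P estimate}
\begin{remark}
Lemma \ref{lem-measure} says that most points are close to a contact point. It gives no lower bound for $|\cA_t|$. The restriction on $\sm$ in Lemma \ref{lem-step} ensures that this loss of resolution is invisible at the scale $\theta$. For the solutions of Theorem \ref{thm-sing} with $\ap<1$, the set of all points which admit a test function has measure zero.
\end{remark}

\section{Special functions and their second differences}\label{sec-special}

In this section $0<\sm<2$ and $0<\ap<\sm/2$ are arbitrary. We write $\|\xi\|=\dist(\xi,\Z)$. We fix, in this order,
\begin{equation}\label{eq-par}
\eta=1-\frac\sm2,\qquad J\in\mathbb N\ \text{ with }\ \eta(J-2)\ge5,\qquad M=3J+3,\qquad \vep=\frac{\ap}{8M}.
\end{equation}

\subsection{A periodic profile}

\begin{lemma}\label{lem-profile}
There are a constant $c_0\in(0,1)$, a $1$-periodic function $g\in C^\infty(\R)$ and a $1$-periodic set $E\subset\R$ with the following properties.

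$(a)$ $E\cap[0,1]$ is a finite union of intervals and has measure at least $1-\vep$.

$(b)$ For every $\xi\in\R$ there is some $s\in[1,2]$ with $|\dt g(\xi,s)|\ge2$.

$(c)$ If $\xi\in E$, $\bar\xi\in\R$ and $a\ge\bar a\ge0$, then for each choice of sign there is some $s\in[1,2]$ with
$$\pm\bigl(a\,\dt g(\xi,s)-\bar a\,\dt g(\bar\xi,s)\bigr)\ge c_0\bigl(a-\bar a+a\|\xi-\bar\xi\|\bigr).$$
\end{lemma}

\begin{proof}
Let $L$ be a large integer and let $p=\vep/33$. Choose labels $\omega_i$, $i\in\Z/L\Z$, independently, equal to $1,-1,0$ with probabilities $p,p,1-2p$. Distances between sites are cyclic. We claim that the following three statements hold with probability tending to one as $L\to\infty$.

(i) For all $i,\bar\imath$ at distance at least $3$ and for each sign, there is some $j$ such that $\omega=\pm1$ within distance $1$ of $i+j$ and of $i-j$, while $\omega=\mp1$ within distance $1$ of $\bar\imath+j$ and of $\bar\imath-j$.

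(ii) For all $i$ and for each sign, there is some $j$ such that $i+j$ and $i-j$ are at distance more than $20$, $\omega_{i+j}=\pm1$, and all other labels within distance $10$ of $i+j$ or $i-j$ vanish.

(iii) At most $3pL$ labels are nonzero.

Statement (iii) follows from the law of large numbers. In (i) and (ii) there are at most $4L^2$ requirements. For a fixed requirement, each $j$ prescribes the labels of at most $42$ sites. These sites are distinct except for a bounded number of values of $j$, and the sites of one $j$ meet those of only a bounded number of others. So we can find $c_1L$ values of $j$ with disjoint sets of distinct sites, where $c_1>0$ is an absolute constant. The requirement therefore fails with probability at most $(1-p^{42})^{c_1L}$. This proves the claim, and we fix $L$ and labels satisfying (i)--(iii).

Take an even function $\phi\ge0$ in $C_c^\infty(-1,1)$ with $\sum_{i\in\Z}\phi(\cdot-i)=1$, and set
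$$g(\xi)=\sum_{i\in\Z}\omega_i\,\phi(L\xi-i),\qquad i(\xi)=\lfloor L\xi+\tfrac12\rfloor .$$
Then $|g|\le1$, and $g(\xi)$ is an average of the labels within distance $1$ of $i(\xi)$. Let $E$ be the set of all $\xi$ such that the labels within distance $5$ of $i(\xi)$ vanish. Then (iii) gives $(a)$.

By periodicity, it suffices to find $s\in\R$ in $(b)$ and $(c)$. By (i), the sum $g(\xi+s)+g(\xi-s)$ takes both values $2$ and $-2$. This gives $(b)$. For $(c)$, put $G(s)=a\,\dt g(\xi,s)-\bar a\,\dt g(\bar\xi,s)$, $i=i(\xi)$ and $\bar\imath=i(\bar\xi)$.

(Case 1: $i$ and $\bar\imath$ are at distance at least $3$.) Take $s=j/L$ with $j$ as in (i). Since $g(\xi)=0$, we have $\pm G(s)=2a+2\bar a(1\pm g(\bar\xi))\ge2a$, which is enough.

(Case 2: $i$ and $\bar\imath$ are at distance at most $2$.) We may write $\bar\xi=\xi+d/L$ modulo $1$, with $|d|\le3$. Now $g(\xi)=g(\bar\xi)=0$. Take $j$ as in (ii). If $L(\xi+s)=i+j+\tau$ with $|\tau|\le4$, then
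$$G(s)=\omega_{i+j}F(\tau),\qquad F(\tau)=a\phi(\tau)-\bar a\phi(\tau+d).$$
The function $F$ is supported in $[-4,4]$, with $\int F=a-\bar a$ and $\int\tau F=\bar ad$. Since $a|d|\le3(a-\bar a)+\bar a|d|$, we get $\max|F|\ge c_0(a-\bar a+a|d|)$ for an absolute constant $c_0$. Both signs of $\omega_{i+j}$ are available and $|d|\ge\|\xi-\bar\xi\|$, so $(c)$ follows.
\end{proof}

\subsection{A weighted lacunary series}
We fix $r\in(0,\frac12)$ so small that the following two conditions hold. First,
\begin{equation}\label{eq-r}
2r\bigl(\|g'\|_\infty+\|g''\|_\infty\bigr)\le c_0/2 .
\end{equation}
Second, there is a smooth $1$-periodic function $e:\R\to[1+\frac\ap2,M]$ which equals $M$ within distance $r$ of $\R\setminus E$, and equals $1+\frac\ap2$ on a subset of $[0,1]$ of measure at least $1-2\vep$. By \eqref{eq-par},
\begin{equation}\label{eq-mean}
e_*:=\int_0^1e\le1+\frac{3\ap}4 .
\end{equation}
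For a large integer $N$ we define
\begin{equation}\label{eq-U}
U(x)=\sum_{k=0}^\infty W_k(x)\,g(N^kx),\qquad W_k(x)=\prod_{j=0}^{k-1}N^{-e(N^jx)} .
\end{equation}
The $k$-th term has $C^1$-norm $O(N^{-k\ap/2})$, so $U$ is a $1$-periodic $C^1$ function. Below, $C$ denotes constants which depend on the choices made so far but not on $N$. We take $N$ large in terms of these constants.

Let $x,\bar x\in\R$ and $t,\bar t\ge0$. Our aim is to study
$$D(y)=t\,\dt U(x,y)-\bar t\,\dt U(\bar x,y),$$
with bounds independent of $x,\bar x,t,\bar t$. At level $k$ we introduce the {\it phases} $\xi_k=N^kx$ and $\bar\xi_k=N^k\bar x$, their distance $h_k=\|\xi_k-\bar\xi_k\|$, and the {\it amplitudes}
$$a_k(s)=tN^{k\sm}W_k(x+N^{-k}s),\qquad \bar a_k(s)=\bar tN^{k\sm}W_k(\bar x+N^{-k}s).$$
The size of level $k$ is measured by
$$T_k(s)=|a_k(s)-\bar a_k(s)|+h_k\max\{a_k(s),\bar a_k(s)\},\qquad T_k=T_k(0).$$
To keep track of the earlier levels we set
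$$Y_{-1}=0,\qquad Y_k=\max\{T_k,\ N^{-\eta}Y_{k-1}\}.$$
Finally, let
$$G_k(s)=a_k(0)\,\dt g(\xi_k,s)-\bar a_k(0)\,\dt g(\bar\xi_k,s).$$
Then $|G_k|\le CT_k$, and \eqref{eq-r} gives
\begin{equation}\label{eq-Glip}
|G_k(s)-G_k(s')|\le\frac{c_0}2\,T_k\quad\text{if }|s-s'|\le r .
\end{equation}

\begin{lemma}\label{lem-growth}
If $N$ is large, then for all $k\ge0$ and $s\in\R$,
\begin{equation}\label{eq-T}
T_{k+1}(Ns)\le2N^{\sm+1}\max\bigl\{N^{-e(\xi_k+s)},N^{-e(\bar\xi_k+s)}\bigr\}\,T_k(s).
\end{equation}
In particular, $T_{k+1}\le N^2T_k$ and $Y_{k+1}\le N^2Y_k$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq-rec}
a_{k+1}(Ns)=N^{\sm-e(\xi_k+s)}a_k(s),
\end{equation}
and the same identity with bars. Let $m$ be the maximum in \eqref{eq-T}. The two numbers inside that maximum differ by at most $Cmh_k\log N$. Also $h_{k+1}\le Nh_k$. Hence $T_{k+1}(Ns)\le N^\sm m\,(C\log N+N)\,T_k(s)$. The last assertions follow from $e\ge1+\frac\ap2$.
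\end{proof}

\begin{lemma}\label{lem-exp}
If $N$ is large, then for all $k\ge0$ and $|s|\le3$,
$$\bigl|N^{k\sm}D(N^{-k}s)-G_k(s)\bigr|\le\frac{c_0}4\,Y_k .$$
\end{lemma}

\begin{proof}
Norms of functions of $s$ are taken on $[-3,3]$. The first two derivatives of $s\mapsto\log W_k(x+N^{-k}s)$ are bounded by $CN^{-1}\log N$. Therefore
\begin{equation}\label{eq-slow}
\|a_k-a_k(0)\|_{C^2}\le CN^{-1}(\log N)\,a_k(0),
\end{equation}
and likewise for $\bar a_k$. Put $d_k=a_k-\bar a_k$ and $V_k=\|d_k'\|_{C^1}$, so that $V_0=0$. For a smooth $1$-periodic function $f$, we write
\begin{equation}\label{eq-split}
\begin{split}
F_k[f]&:=a_kf(\xi_k+\cdot)-\bar a_kf(\bar\xi_k+\cdot)\\
&\phantom{:}=d_kf(\xi_k+\cdot)+\bar a_k\bigl(f(\xi_k+\cdot)-f(\bar\xi_k+\cdot)\bigr).
\end{split}
\end{equation}
This identity and \eqref{eq-slow} show that
\begin{equation}\label{eq-F}
\|F_k[f]\|_{C^2}\le C\|f\|_{C^3}(T_k+V_k).
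\end{equation}

By \eqref{eq-rec}, $d_{k+1}(s)=N^\sm F_k[N^{-e}](s/N)$. Since $\sm-2=-2\eta$, we obtain
$$V_{k+1}\le C(\log N)^3N^{\sm-2-\ap/2}(T_k+V_k)\le N^{-2\eta}(T_k+V_k).$$
If $N^\eta\ge2$, induction on $k$ now gives
\begin{equation}\label{eq-V}
V_k\le2N^{-2\eta}Y_{k-1}\le2N^{-\eta}Y_k,\qquad T_k+V_k\le2Y_k .
\end{equation}

Set $w_j=F_j[g]$. From \eqref{eq-U},
$$N^{k\sm}D(N^{-k}s)=\sum_{j=0}^\infty N^{(k-j)\sm}\,\dt w_j(0,N^{j-k}s).$$
We estimate three groups of terms.

For $j<k$ we use \eqref{eq-F}, \eqref{eq-V} and $Y_j\le N^{\eta(k-j)}Y_k$. These terms contribute at most
$$C\sum_{j<k}N^{-2\eta(k-j)}Y_j\le CN^{-\eta}Y_k .$$

For $j>k$ we use $|w_j(\tau)|\le CT_j(\tau)$, which holds for all $\tau\in\R$. By \eqref{eq-T},
$$N^{(k-j)\sm}T_j(N^{j-k}s)\le(2N^{-\ap/2})^{j-k}\,T_k(s).$$
For $|s|\le3$ we have $T_k(s)\le C(T_k+V_k)$. So these terms contribute at most $CN^{-\ap/2}Y_k$.

For $j=k$, we freeze $d_k$ and $\bar a_k$ at $s=0$ in \eqref{eq-split} and find that
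$$|\dt w_k(0,s)-G_k(s)|\le CV_k+CN^{-1}(\log N)\,T_k .$$
By \eqref{eq-V}, the total error is at most $C(N^{-\eta}+N^{-\ap/2})Y_k$.
\end{proof}

\subsection{Decay estimate along the levels}
We call a level $k$ {\it exceptional} unless either $a_k(0)\ge\bar a_k(0)$ and $\xi_k\in E$, or $\bar a_k(0)\ge a_k(0)$ and $\bar\xi_k\in E$. We set
$$\cN=\{k\ge0:\ k\text{ is not exceptional and }Y_k=T_k\}.$$
By Lemma \ref{lem-profile}$(c)$, \eqref{eq-Glip} and Lemma \ref{lem-exp}, for each $k\in\cN$ there is some $s_k\in[1,2]$ such that
\begin{equation}\label{eq-pos}
N^{k\sm}D(N^{-k}s)\ge\frac{c_0}4\,Y_k\quad\text{for }|s-s_k|\le r .
\end{equation}
The next lemma shows that these levels control all the others.

\begin{lemma}\label{lem-decay}
If $N$ is large and $x,\bar x\in E$, then $\sum_{k\ge0}Y_k\le C_N\sum_{k\in\cN}Y_k$. Here $C_N$ does not depend on $x,\bar x,t,\bar t$, and the sums may be infinite.
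\end{lemma}

\begin{proof}
We first claim that if $k<l<p$, and both $k$ and $l$ are exceptional, then
\begin{equation}\label{eq-kill}
T_p\le N^{2(p-k)+2-M}\,T_k .
\end{equation}

(Case 1: $h_k<r$.) Both phases at level $k$ lie within distance $r$ of $\R\setminus E$. So \eqref{eq-T} gives $T_{k+1}\le N^{4-M}T_k$, and \eqref{eq-kill} follows from Lemma \ref{lem-growth}.

(Case 2: $h_k\ge r$.) We evaluate all amplitudes at $s=0$. At level $k$ both are at most $T_k/r$. By \eqref{eq-rec}, each step multiplies an amplitude by at most $N^2$. At an exceptional level, the larger amplitude is multiplied by at most $N^{2-M}$. Thus at level $l$ the smaller amplitude is at most $N^{2(l-k)-M}T_k/r$, and the larger is at most $N^{2(l-k)}T_k/r$. Since $l$ is exceptional, both are at most $N^{2(l+1-k)-M}T_k/r$ at level $l+1$. Hence $T_p\le(2/r)N^{2(p-k)-M}T_k$, and the claim is proved.

Now consider a block of levels $k+1,\dots,k+J$, where $k\ge0$. Let $k_1$ be its first exceptional level, if there is one. If $p$ is the third or a later exceptional level of the block, then \eqref{eq-kill} and $T_{k_1}\le N^JY_{p-1}$ give
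$$T_p\le N^{3J+2-M}Y_{p-1}\le N^{-\eta}Y_{p-1}.$$
So if the block does not meet $\cN$, then $Y_p=N^{-\eta}Y_{p-1}$ for all but at most two of its levels, and
$$Y_{k+J}\le N^{4-\eta(J-2)}Y_k\le\tfrac12Y_k.$$
If the block contains some $l\in\cN$, then $Y_{k+J}\le N^{2J}Y_l$. In either case,
$$Y_{k+J}\le\tfrac12Y_k+N^{2J}\sum_{l\in\cN,\ k<l\le k+J}Y_l .$$
Since $x,\bar x\in E$, we have $0\in\cN$. Summing over $k=0,J,\dots,mJ$ and letting $m\to\infty$, we get $\sum_mY_{mJ}\le2N^{2J}\sum_{l\in\cN}Y_l$. The remaining levels are controlled by $Y_{k+1}\le N^2Y_k$.
\end{proof}

From now on $N>5$ is fixed so that the preceding lemmas hold. Given positive constants $\Ld_0,\Ld_1,\dots$, let $\cK_*$ be the set of even kernels $K\in C^\infty(\R^n\setminus\{0\})$ with
\begin{equation}\label{eq-Kstar}
K(y)\ge(2-\sm)|y|^{-n-\sm},\qquad|\n^jK(y)|\le\Ld_j|y|^{-n-\sm-j}\quad(j=0,1,\dots).
\end{equation}
This set is convex, and it is compact under locally uniform convergence in $\R^n\setminus\{0\}$.

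\begin{cor}\label{cor-pair}
The constants $\Ld_j$ can be chosen so that the following holds for all $x,\bar x\in E$ and $t,\bar t\ge0$. If $\int_\R D^+(y)|y|^{-1-\sm}dy<\infty$, then $\int_\R|D(y)||y|^{-1-\sm}dy<\infty$, and there is some $K\in\cK_*$ with
$$\int_{\R^n}D(y_1)K(y)\,dy\ge0 .$$
\end{cor}

\begin{proof}
The intervals $N^{-k}[s_k-r,s_k+r]$ are disjoint. So \eqref{eq-pos} and the hypothesis show that $\Sigma:=\sum_{k\in\cN}Y_k$ is finite.

By Lemma \ref{lem-exp}, $|D(y)|\le CN^{-k\sm}Y_k$ for $|y|\le3N^{-k}$. By periodicity, $|D|\le CY_0$ on $\R$. We integrate out $y_2,\dots,y_n$, split the line into the sets $\{3N^{-k-1}<|y|\le3N^{-k}\}$ and $\{|y|>3\}$, and apply Lemma \ref{lem-decay}. This gives
$$\int_{\R^n}\frac{|D(y_1)|}{|y|^{n+\sm}}\,dy=c_{n,\sm}\int_\R\frac{|D(y)|}{|y|^{1+\sm}}\,dy\le C_*\Sigma,$$
where $C_*$ is independent of $x,\bar x,t,\bar t$.

Fix a radial function $\psi\ge0$ in $C_c^\infty(B_r)$ with integral one. Let $\mathbf e_1$ be the first coordinate vector, and define
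$$\frac{K(y)}{2-\sm}=\frac1{|y|^{n+\sm}}+\frac{2C_*}{c_0}\sum_{k\in\cN}N^{k(n+\sm)}\bigl[\psi(N^ky-s_k\mathbf e_1)+\psi(N^ky+s_k\mathbf e_1)\bigr].$$
The $k$-th term is supported in $\{\frac12\le N^k|y|\le\frac52\}$, and these rings are disjoint. Hence $K$ satisfies \eqref{eq-Kstar} with constants independent of $\cN$ and of the $s_k$. Since $D$ is even, \eqref{eq-pos} yields
$$\frac1{2-\sm}\int_{\R^n}D(y_1)K(y)\,dy\ge-C_*\Sigma+\frac{2C_*}{c_0}\cdot2\cdot\frac{c_0}4\,\Sigma=0.\qedhere$$
\end{proof}

\begin{lemma}\label{lem-rough}
For almost every $x\in\R$ we have $\limsup_{y\to0}|\dt U(x,y)|/|y|^{1+\ap}=\infty$. If $1+\ap\le\sm$, then also $\int_\R|\dt U(x,y)||y|^{-1-\sm}dy=\infty$ for almost every $x$.
\end{lemma}

\begin{proof}
The map $x\mapsto Nx$ is ergodic on $\R/\Z$. By Birkhoff's theorem, $W_k(x)=N^{-k(e_*+o(1))}$ for almost every $x$. Fix such a point, and take $\bar x=x$, $t=1$ and $\bar t=0$. Then $T_k=N^{k\sm}W_k(x)$.

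Since $\eta+\sm=1+\frac\sm2>e_*$, we have $N^{\eta k}T_k\to\infty$. As $N^{\eta k}Y_k=\max_{j\le k}N^{\eta j}T_j$, it follows that $Y_k=T_k$ for infinitely many $k$. For each such $k$, Lemma \ref{lem-profile}$(b)$, \eqref{eq-Glip} and Lemma \ref{lem-exp} give an interval in $[\frac12,\frac52]$ of length $2r$ on which
$$|\dt U(x,N^{-k}s)|\ge W_k(x).$$
Both assertions now follow from \eqref{eq-mean}.
\end{proof}

\section{Regularity theory}\label{sec-reg}

\subsection{Pointwise differentiability}
We begin with the extremal inequalities, which cover linear equations with measurable, possibly nonsymmetric kernels.

\begin{thm}\label{thm-diff}
There is a constant $c=c(n)>0$ with the following property. Assume that $2-\sm\le c(\ld/\Ld)^n$. Let $v$ be bounded on $\R^n$ and continuous in $B_1$, and suppose that for some constant $C_0>0$,
$$\cM^-v\le C_0\quad\text{and}\quad\cM^+v\ge-C_0\quad\text{in }B_1$$
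in the viscosity sense. Then $v$ is $C^{1,1/4}$ at every point of $B_1$ outside a set of Hausdorff dimension at most $n-c(\ld/\Ld)^n$.
\end{thm}

\begin{proof}
We may assume that $\ld=1$. If $c$ is small, then $\sm\ge15/8$ and $|\fb_K|\le1$ in \eqref{eq-drift}. Hence, for any $x_0\in B_1$ and small $R>0$, the function $v(x_0+R\,\cdot)/(\sup|v|+C_0)$ belongs to $\cS$. So it suffices to prove the assertion in $Q_0$ for $v\in\cS$.

We apply Lemma \ref{lem-step} repeatedly. We use $(b)$ for each cube where it is available. Otherwise we use $(a)$, and we call the step {\it bad}. Let $Q$ be a cube of side $\theta^k$ obtained in this way, and let $b(Q)$ be the number of bad steps leading to it. Then there is an affine function $\ell_Q$ such that
\begin{equation}\label{eq-iter}
\theta^{-\frac32k+2b(Q)}\,(v-\ell_Q)(x_Q+\theta^k\,\cdot)\in\cS .
\end{equation}

The number of cubes of side $\theta^k$ for which $m$ prescribed steps are bad is at most $2^{-16m}\theta^{-nk}$. There are $2^k$ sets of steps. So at most $2^{-k}\theta^{-nk}$ of these cubes satisfy $b(Q)\ge k/8$. Since $\theta=2^{-q}$, the points lying in such a cube for infinitely many $k$ form a set of dimension at most $n-1/q\le n-c\Ld^{-n}$.

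Let $x$ be any other point of $Q_0$. By \eqref{eq-iter}, for every large $k$ there is an affine function $\ell_k$ with $|v-\ell_k|\le C\theta^{5k/4}$ in $B_{\theta^k}(x)$. Comparing two consecutive ones in $B_{\theta^{k+1}}(x)$, we get
$$|\ell_{k+1}(x)-\ell_k(x)|+\theta^{k+1}|\n\ell_{k+1}-\n\ell_k|\le C\theta^{5k/4}.$$
Thus $\ell_k$ converges to an affine function $\ell$ with $|v-\ell|(x+y)=O(|y|^{5/4})$.
\end{proof}

\subsection{Partial regularity}
We use two known facts about a bounded viscosity solution $u$ of \eqref{eq-main}, for $1<\sm<2$ and kernels satisfying \eqref{eq-K0} and \eqref{eq-K1}. First, $u\in C^{1,\ap_0}_{\rm loc}(B_1)$ for some $\ap_0>0$. Second, in the viscosity sense,
\begin{equation}\label{eq-diffq}
\cM^-[u(\cdot+h)-u]\le0\le\cM^+[u(\cdot+h)-u]\quad\text{in }B_{1-|h|},
\end{equation}
and this remains true when the extremal operators are taken only over kernels satisfying \eqref{eq-K1}. See \cite[Theorems 5.9 and 13.1]{CS1} for even kernels, and \cite{KL2} and \cite[Section 4.3]{KL1} for the general case.

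\begin{thm}\label{thm-partial}
Let $c=c(n)$ be as in Theorem \ref{thm-diff}, and assume that $2-\sm\le c(\ld/\Ld)^n$. Let $\cI$ be an operator \eqref{eq-I} whose kernels satisfy \eqref{eq-K0} and \eqref{eq-K1}, and let $u$ be a bounded viscosity solution of $\cI u=0$ in $B_1$. Then $u$ is $C^{2,1/4}$ and classical at every point of $B_1$ outside a set of Hausdorff dimension at most $n-c(\ld/\Ld)^n$.
\end{thm}

\begin{proof}
Let $B$ be a ball with $\overline B\subset B_1$, and let $\zeta\in C_c^\infty(B_1)$ equal $1$ near $\overline B$. For small $h$, consider the difference quotient of $(1-\zeta)u$ with increment $h$. It vanishes in a fixed neighborhood of $\overline B$. Moving the difference onto the kernel and using \eqref{eq-K1}, we see that $\cL_K$ of this quotient is bounded in $B$ by a constant $C_0$ independent of $h$ and $K$.

By \eqref{eq-diffq} for this class of kernels, the difference quotients $v_h$ of $\zeta u$ satisfy $\cM^-v_h\le C_0$ and $\cM^+v_h\ge-C_0$ in $B$. Since $\zeta u\in C^1_c(\R^n)$, the quotients in the coordinate directions converge uniformly on $\R^n$. Viscosity inequalities pass to uniform limits, so each derivative $\partial_i(\zeta u)$ satisfies the same inequalities.

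The proof of Theorem \ref{thm-diff} is local and applies in $B$. Hence $\n u$ is $C^{1,1/4}$ at every $x\in B$ outside a set of the stated dimension. Integrating along segments, we find that $u$ is $C^{2,1/4}$ at such a point $x$. It then admits test functions from above and from below which are fixed quadratic polynomials in $B_\vep(x)$. For these, $\cI\psi(x)=\cI u(x)+O(\vep^{2-\sm})$. Letting $\vep\to0$ gives $\cI u(x)=0$.
\end{proof}

\subsection{Almost everywhere singular solutions}

\begin{thm}\label{thm-sing}
Let $n\ge1$, $0<\sm<2$ and $\ap>0$. There exist an operator $\cI$ of the form \eqref{eq-I}, with even kernels satisfying \eqref{eq-Kstar}, and a bounded function $u\in C^1(\R^n)$ such that

$(a)$ $\cI u=0$ in $B_1$ in the viscosity sense;

$(b)$ $\limsup_{y\to0}|\dt u(x,y)|/|y|^{1+\ap}=\infty$ for almost every $x\in B_1$;

$(c)$ if $\sm>1$, then for almost every $x\in B_1$,
$$\int_{\R^n}\frac{(\dt u(x,y))^+}{|y|^{n+\sm}}\,dy=\int_{\R^n}\frac{(\dt u(x,y))^-}{|y|^{n+\sm}}\,dy=\infty .$$
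\end{thm}

\begin{proof}
Decreasing $\ap$, we may assume that $\ap<\sm/2$, and that $1+\ap\le\sm$ if $\sm>1$. Let $U$, $E$ and $\cK_*$ be as in Section \ref{sec-special}. Choose a nonempty open interval $E_0\subset E$ and set $u(x)=U(x_1)$. The class $\cK_*$ is invariant under the dilations $K\mapsto R^{n+\sm}K(R\,\cdot)$. So it suffices to prove the theorem with the slab $\Omega=\{x:x_1\in E_0\}$ in place of $B_1$.

Let
$$\cR=\Bigl\{x\in\Omega:\int_{\R^n}\frac{|\dt u(x,y)|}{|y|^{n+\sm}}\,dy<\infty\Bigr\}.$$
We apply Corollary \ref{cor-pair} with $(t,\bar t)=(1,0)$ and $(t,\bar t)=(0,1)$. It shows that a point $x\in\Omega$ belongs to $\cR$ as soon as one of the two integrals in $(c)$ is finite. Thus $(b)$ and $(c)$ follow from Lemma \ref{lem-rough}. It also follows that $\cR$ contains every point of $\Omega$ at which $u$ has a test function. In particular $\cR\ne\emptyset$.

We claim that for all $x,z\in\cR$ there is some $K\in\cK_*$ with
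\begin{equation}\label{eq-two}
\cL_Ku(z)\le0\le\cL_Ku(x).
\end{equation}
The set $\{(\cL_Ku(x),\cL_Ku(z)):K\in\cK_*\}\subset\R^2$ is convex, and it is compact by dominated convergence. Suppose that it misses the closed quadrant $[0,\infty)\times(-\infty,0]$. Strict separation then gives $t,\bar t\ge0$ such that $t\,\cL_Ku(x)-\bar t\,\cL_Ku(z)<0$ for every $K\in\cK_*$. This contradicts Corollary \ref{cor-pair}, and the claim follows.

We now define
$$\cK_z=\{K\in\cK_*:\cL_Ku(z)\le0\},\qquad\cI v(x)=\inf_{z\in\cR}\,\sup_{K\in\cK_z}\cL_Kv(x).$$
The families $\cK_z$ are nonempty by \eqref{eq-two}. The point $z$ serves only as an index, so $\cI$ is a translation invariant operator of the form \eqref{eq-I}. For $x\in\cR$, the choice $z=x$ gives $\cI u(x)\le0$, while \eqref{eq-two} gives $\cI u(x)\ge0$.

Finally, let $\psi$ be a test function for $u$ from above at $x\in\Omega$. Then $x\in\cR$ and $\dt\psi(x,\cdot)\ge\dt u(x,\cdot)$. Hence $\cI\psi(x)\ge\cI u(x)=0$. Test functions from below are treated in the same way. This proves $(a)$.
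\end{proof}

\begin{remark}
(1) The kernels in Theorem \ref{thm-sing} satisfy \eqref{eq-K0} and \eqref{eq-K1}. So for every $n$ and every $\sm\in(1,2)$, Theorem \ref{thm-partial} becomes false without a bound on $\Ld/\ld$. Part $(c)$ also shows that the $W^{\sm,\vep}$-estimate of \cite{Y} does not extend to the class \eqref{eq-K0}, even for solutions of translation invariant equations.

(2) The ratio $\Ld/\ld$ produced by the construction is much larger than the bound in Theorem \ref{thm-partial}. We have not determined the optimal threshold.
\end{remark}

\end{document}
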